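\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainresult}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\newcommand{\SM}{\overline{\mathcal M}}
\newcommand{\M}{\overline M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\drat}{\delta_{\mathrm{rat}}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Proj}{Proj}
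\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Arbitrary cotangent coefficients]{Log minimal model program for the moduli space of stable pointed curves: Arbitrary cotangent coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g\ge4$. For $\alpha>5/9$ and all $\beta_i\ge0$, we realize the ample model of $K+\alpha\delta+\sum\beta_i\psi_i$ on $\SM_{g,n}$ as the good moduli space of a stack of pointed Gorenstein curves defined by explicit linear inequalities. In particular, we run the log minimal model program of the pair $(\SM_{g,n},\alpha\delta)$ for $\alpha>5/9$. After adding a multiple of the kappa class of $\SM_g$, the construction reaches every $\alpha\ge0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Hassett--Keel program aims to describe the log canonical models of $\M_{g,n}$ as moduli spaces of singular curves. Hassett and Hyeon constructed its first contraction and first flip for $n=0$ \cite{HH1,HH2}. Alper, Fedorchuk, Smyth and van der Wyck \cite{AFSW} then showed that the ample model of
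\[
K_{\SM_{g,n}}+\alpha\delta+(1-\alpha)\psi
\]
is the good moduli space of an explicit stack for $\alpha>2/3-\eps$. The coefficient $1-\alpha$ makes a marked point behave like one branch of a node, and their induction depends on this. It excludes the divisor $K+\alpha\delta$, which governs the log minimal model program of the pair $(\SM_{g,n},\alpha\delta)$ itself.

Codogni, Tasin and Viviani \cite{CTV} let the coefficients vary in the range of the first flip, and Smyth \cite{Sm} treated genus one. Below $2/3$, critical values were predicted in \cite{AFS}, and Tasin and Viviani \cite{TV} restricted the singularities of $\Theta$-semistable curves accordingly. Gori, Modin and Pernice \cite{GMP1,GMP2} constructed proper moduli spaces of curves with at worst $A_5$-singularities, which are not projective. Constructing the next flip and extending the chamber decomposition is Problem 5.7 of \cite{AHL}.

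In this paper, we remove the restriction on the cotangent coefficients and cross all the walls above $5/9$. Let $\kappa_0$ be the pullback of $12\lambda-\delta$ from $\SM_g$. For a rational vector $v=(\alpha,\beta_1,\dots,\beta_n,\gamma)$, set
\[
D(v)=K_{\SM_{g,n}}+\alpha\delta+\sum\beta_i\psi_i+\gamma\kappa_0,\qquad
\M_{g,n}(v)=\Proj\bigoplus_{m\ge0}H^0\bigl(\SM_{g,n},\lfloor mD(v)\rfloor\bigr).
\]
We assume throughout that
\begin{equation}\label{E:range}
0\le\alpha<\tfrac{11}{12},\qquad \beta_i,\gamma\ge0,\qquad 9\alpha+3\gamma>5,\qquad 2\alpha+3\beta_i>1.
\end{equation}
For $\gamma=0$, this says that $5/9<\alpha<11/12$ and that the $\beta_i\ge0$ are arbitrary. Nothing is lost by the upper bound, since $D(v)$ is ample for $11/12\le\alpha\le1$.

\begin{mainresult}
Let $g\ge4$ and $n\ge0$, and let $v$ satisfy \eqref{E:range}.
\begin{enumerate}
\item The $v$-stable curves of Definition \ref{D:stable} form a normal, irreducible, open substack $\SM_{g,n}(v)$ of the stack of pointed Gorenstein curves.
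\item There is a good moduli space morphism $\SM_{g,n}(v)\to\M_{g,n}(v)$. The target is projective, and a multiple of $D(v)$ descends to an ample line bundle on it.
\item The stack changes only along the finitely many hyperplanes on which one of the inequalities \eqref{E:stable} is an equality. For $v^\pm$ in the region \eqref{E:range} and sufficiently close to $v$, there is a diagram
\[
\xymatrix{
\SM_{g,n}(v^+)\ar@{^(->}[r]\ar[d]&\SM_{g,n}(v)\ar[d]&\SM_{g,n}(v^-)\ar@{_(->}[l]\ar[d]\\
\M_{g,n}(v^+)\ar[r]&\M_{g,n}(v)&\M_{g,n}(v^-)\ar[l]}
\]
with open immersions in the top row and projective morphisms in the bottom row.
\end{enumerate}
\end{mainresult}

The line $\beta_i=1-\alpha$, $\gamma=0$ is the one studied in \cite{AFSW}. Off this line, the curves need not have double points only. Consider an integral curve with one singularity, of type $A_k$, whose normalization is non-hyperelliptic of genus at least $3$. Let $r$ markings fall into the singular point so that each sprouts its own branch. For the divisor $K+\alpha\delta$, Definition \ref{D:stable} gives the following thresholds.
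\[
\begin{array}{c|cccc}
(k,r)&(2,1)&(2,2)&(3,1)&(4,1)\\ \hline
\text{resulting singularity}&A_3&D_4&D_4&D_5\\
\text{stable if and only if }\alpha\le&8/11&7/11&3/5&23/39
\end{array}
\]
For $\alpha=0$, $\beta_i=1/2$ and $\gamma=2$, the curve with $(k,r)=(2,4)$ is stable. It has an elliptic $5$-fold point, which is not a complete intersection.

\begin{remark*}
We do not treat $g\le3$, or the region $9\alpha+3\gamma\le5$, where unmarked triple points are expected \cite{AFS}. When three of the inequalities $2\alpha+3\beta_i>1$ become equalities, $D(v)$ has degree zero on a family of rational tails, so markings should then be allowed to collide.
\end{remark*}

The proof does not proceed wall by wall. For a smooth curve $C$ over a valued field, a model with $A$-singularities is determined by its Hodge lattice in $H^0(C,\omega_C)$. We extend the height of $D(v)$ to a convex function on all lattices, and show that every minimizer comes from such a model. The key point is that this can be proved by passing to \emph{sub}lattices only (Theorem \ref{T:descent}). The terms contributed by the markings cannot increase on a sublattice, so their coefficients play no role in this step. Minimizing over integral models is an idea taken from Koll\'ar \cite{Ko}, and our convex function is a variant of the Chow weight used in \cite{Mu,CH}.

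\subsection*{Outline of the paper}
Section \ref{S:stability} defines $v$-stability and relates its inequalities to test configurations. Section \ref{S:lattices} constructs the convex function, and Section \ref{S:local} describes its minimizers. Section \ref{S:criterion} shows that their special fibres are exactly the $v$-stable curves. Section \ref{S:existence} constructs the good moduli space and identifies it with $\M_{g,n}(v)$.

\subsection*{Notation}
We work over $\CC$. Curves are reduced, connected and projective. A point has type $A_k$ if it is formally $y^2=x^{k+1}$, so that a smooth point has type $A_0$. We use the following fact \cite[Proposition 2.1]{AFS}.
\begin{itemize}
\item[$(*)$] If a subcurve of a Gorenstein curve meets its complement with length one at a point, then that point is a node.
\end{itemize}
For the standard relations on $\SM_{g,n}$, the nefness of $\lambda$ and $\psi_i$, and the ampleness of $\kappa=12\lambda-\delta+\psi$, see \cite{ACG}.

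\section{$v$-stability}\label{S:stability}

Here we attach to each pointed Gorenstein curve an unpointed one, its core, and define stability in terms of hyperelliptic open subsets of the core.

\subsection{The core of a pointed curve}
Let $\cG_{g,n}$ be the stack of Gorenstein curves of genus $g$ with $n$ distinct smooth markings such that $\omega(\sum p_i)$ is ample. The next statement is due to Knudsen \cite{Kn} for nodal curves; see \cite{Pe} for related results on $A$-singularities.

\begin{proposition}\label{P:tower}
The stack $\cG_{g,n+1}$ is the universal curve over $\cG_{g,n}$. If $X'$ corresponds to $q\in X$, there is a contraction $\rho\colon X'\to X$ with $R\rho_*\cO=\cO$ and
\[
\rho^*\omega_X(p_1+\dots+p_n)=\omega_{X'}(p_1+\dots+p_n).
\]
If $q$ is a non-nodal singularity, then $\rho^{-1}(q)$ is a line meeting the rest of $X'$ at a single non-nodal point.
\end{proposition}

\begin{proof}
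Take a family $X$ with an extra section $q$, with ideal $I$. Near smooth points of the fibres we use Knudsen's construction. Near a singular point, duality gives an exact sequence $0\to\cO\to I^\vee\to\cO_q\to0$ and $\mathcal Ext^{>0}(I,\cO)=0$, compatibly with base change. Thus $I^\vee$ has generators $1,\theta$, with module of relations $I$. The scheme $X'=\PP(I^\vee)\subset X\times\PP^1$ has the resolution
\[
0\to I(-1)\xrightarrow{\ a\,\mapsto\, az_1-\theta(a)z_0\ }\cO\to\cO_{X'}\to0,
\]
which remains exact on fibres. Hence $X'$ is flat and $R\rho_*\cO=\cO$. Dualizing the resolution gives $\omega_{X'}=\rho^*\omega_X$.

The single equation $z_0=0$ defines a section, which therefore lies in the smooth locus. In particular the fibres are reduced. By adjunction, the new line meets the rest of its fibre in a scheme of length two. If this scheme has two points, they are nodes by $(*)$, and $q$ is a node. Otherwise it is supported at one non-nodal point.

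Conversely, let $X'\in\cG_{g,n+1}$. Then $\omega(p_1+\dots+p_n)$ is nef, and can have degree zero only on the component $Z$ containing $p_{n+1}$. In that case, adjunction shows that $Z$ is a $2$-marked rational tail or a line meeting the rest in length two. The first case is Knudsen's.

In the second case, collapse $Z$ to a point $q$ and put $\cO_X=\rho_*\cO$. Then $R^1\rho_*\cO=0$. The sheaf $\omega_{X'}$ is trivial on $Z$, hence near $Z$, so $\omega_X=\rho_*\omega_{X'}$ is invertible. The sheaf $\rho_*\cO(p_{n+1})$ is a torsion-free extension of $\cO_q$ by $\cO_X$, so it equals $I^\vee$. The resulting map $X'\to\PP(I^\vee)$ is finite and birational between curves of the same genus, and so is an isomorphism.

In families, the contraction is defined by large powers of $\omega(p_1+\dots+p_n)$. These have no $H^1$ on the fibres, so the contraction commutes with base change. The two constructions are inverse because they are so on fibres.
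\end{proof}

Forgetting all the markings contracts $X$ to its \emph{core} $Y$. Let $\cX_n\subset\cG_{g,n}$ be the open substack where the core has only $A$-singularities. The stack $\cX_0$ is smooth and irreducible, and $\cX_0\smallsetminus\SM_g$ has codimension two. The morphism $\cX_n\to\cX_0$ is flat, projective and Gorenstein. Hence $\cX_n$ is normal and irreducible, and $\cX_n\smallsetminus\SM_{g,n}$ has codimension two.

A \emph{rational tail} is a connected nodal subcurve of genus zero meeting the rest of the curve in one node. Let $\delta_{0,S}$ be the Cartier divisor of curves with a rational tail marked by $S$, and let $\drat=\sum_S\delta_{0,S}$. For $i\in I$, let $\psi_i^I$ be the cotangent line at $p_i$ after forgetting the markings outside $I$. Put $\omega_i=\psi_i^{\{i\}}$. By Proposition \ref{P:tower}, $\omega_Y$ pulls back to $\omega_X$ away from the rational tails. So, as for nodal curves,
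\begin{equation}\label{E:psi}
\psi_i^I=\omega_i+\sum_{S\ni i,\ |S\cap I|\ge2}\delta_{0,S}.
\end{equation}

Put
\[
c=\frac{11-12\alpha}{2-\alpha+\gamma},\qquad \tau=\frac{2-\alpha}{2-\alpha+\gamma},\qquad b_i=\frac{1+\beta_i}{2-\alpha+\gamma}.
\]
Then \eqref{E:range} gives $0<c<3$ and $b_i>\frac23\tau>0$. Since $K=13\lambda-2\delta+\psi$, the divisor $D(v)$ is a positive multiple of
\begin{equation}\label{E:L}
L=\kappa_0+\frac\tau3(2\psi-3\drat)+\sum_i\Bigl(b_i-\frac23\tau\Bigr)\psi_i-c\lambda.
\end{equation}
This formula extends $L$ to $\cX_n$, with $\kappa_0$ the Deligne pairing $\langle\omega_Y,\omega_Y\rangle$.

\subsection{Definition of $v$-stability}

Let $X\in\cX_n$ have core $Y$, and let $X^\circ$ be the subcurve left after removing the rational tails.

\begin{definition}[Legs and arms]
A \emph{leg} of $X$ is a maximal rational tail, or a marking that lies on no rational tail. An \emph{arm} is a component of $X^\circ$ whose intersection with the smooth locus of $X^\circ$ is isomorphic to $\Aff^1$. An arm \emph{carries} the markings lying on it or on rational tails attached to it.

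The \emph{weight} of a set of markings is $0$ if the set is empty, $b_i$ if it is $\{p_i\}$, and $\tau$ otherwise. A leg or an arm has the weight of its set of markings.
\end{definition}

An arm is either contracted to a non-nodal singularity of $Y$, or maps onto a component of $Y$ whose smooth part is $\Aff^1$. We call such a component of $Y$ \emph{dangling}.

\begin{definition}[Test pairs]
A \emph{piece of type $k$}, for $k\ne1$, is an open subset $H\subset Y$ isomorphic to an affine curve $y^2=f(x)$ with $\deg f=k+1$. A \emph{test pair} $(\cH,Q)$ consists of a finite set $\cH$ of disjoint pieces and a finite set $Q$ of points outside them, none of which is a node, such that:
\begin{enumerate}
\item every boundary point of a piece is a node or belongs to $Q$;
\item every smooth point in $Q$ is a boundary point of a piece of type at least $4$;
\item every connected component of $Y\smallsetminus Q$ isomorphic to $\Aff^1$ belongs to $\cH$.
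\end{enumerate}
\end{definition}

Define
\[
m_{2h}=2h-1,\quad w_{2h}=(2h-1)^2-ch^2,\qquad m_{2h+1}=h,\quad w_{2h+1}=2h^2-c\,\tfrac{h(h+1)}2.
\]
For a piece $H$ of type $k$ and a point $q$ of type $A_k$, put
\[
w(H)=w_k+m_kb(H),\qquad w(q)=w_k+m_kb(q).
\]
If $k\ge2$, then $b(H)$ is the sum of the weights of the legs over $H$, and $b(q)$ is the sum of the weights of the arms contracted to $q$. If $k=0$, then $b(H)$ and $b(q)$ are the weights of the sets of all markings over $H$ and over $q$.

\begin{definition}[$v$-stability]\label{D:stable}
A curve $X\in\cX_n$ is \emph{$v$-stable} if every test pair on its core satisfies
\begin{equation}\label{E:stable}
\sum_{q\in Q}w(q)\le\sum_{H\in\cH}w(H).
\end{equation}
\end{definition}

For example, take $n=\gamma=0$. A nodally attached elliptic tail, elliptic bridge or Weierstrass tail requires $w_2\ge0$, $w_3\ge0$ or $w_4\ge0$. These are the thresholds $9/11$, $7/10$ and $2/3$ of \cite{AFSW}. The equations $w_5=1$, $w_5=1+w_3$, $w_5=0$, $w_6=0$ and $w_7=1$ give the values $19/29$, $12/19$, $17/28$, $49/83$ and $32/55$ predicted in \cite{AFS}.

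\subsection{Test configurations}
A \emph{test configuration} of $Y$ is a $\Gm$-equivariant family in $\cX_0$ over $\Aff^1_t$ with fibre $Y$ at $t=1$. An equivariant line bundle on $\Aff^1$ has \emph{weight} $a$ if it is generated by $t^{-a}$ times an invariant trivialization over $t\neq0$. The characters in the next lemma were computed in \cite{AFS}, and closely related degenerations are studied in \cite{GMP1,TV}.

\begin{lemma}\label{L:test}
A test configuration of $Y$ determines test pairs $(\cH_a,Q_a)$ for $a=1,2,\dots$, almost all empty, with the following properties.
\begin{enumerate}
\item The weight of $\kappa_0-c\lambda$ is the sum, over all $a$, of $w_k$ for each piece of type $k$ in $\cH_a$ and $-w_k$ for each $A_k$-point in $Q_a$.
\item The weight of $\omega$ along the orbit closure of $p\in Y$ is the sum, over all $a$, of $m_k$ if $p$ lies on a piece of type $k$ in $\cH_a$, and $-m_k$ if $p$ is an $A_k$-point in $Q_a$.
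\end{enumerate}
Every test pair occurs as $(\cH_1,Q_1)$ for a test configuration whose other pairs are empty.
\end{lemma}

\begin{proof}
Call a component of the central fibre \emph{moving} if $\Gm$ acts nontrivially on it. Let $z$ be a fixed point of type $A_k$, $k\ne1$, on a moving component. The local parameters of the branches at $z$ have a common weight $\pm a_z$, with $a_z>0$. We call $z$ attracting or repelling according to the sign, where $t$ has weight $1$.

If $z$ is attracting, the points flowing to it form an open cone $y^2=f(x,t)$, which meets $Y$ in a piece $H_z$ of type $k$. If $z$ is repelling, its deformation parameters have negative weights. The singularity then persists, and exactly one point $q_z\in Y$ flows to $z$. Put
\[
\cH_a=\{H_z:a_z\ge a\},\qquad Q_a=\{q_z:a_z\ge a\}.
\]

We check that this is a test pair. A moving component joining points of types $A_k$ and $A_{k'}$ has $\omega$-degree $m_k+m_{k'}$, which must be positive. Follow a branch at an attracting point $z$ to the other fixed point of its component. There are three possibilities.
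\begin{itemize}
\item That point is repelling, with the same $a_z$.
\item It is a node that persists in $Y$.
\item It is a node with equation $xy=t^j$. The next component then moves with weight $a_z+j$, and ends at a repelling singular point by positivity of its degree.
\end{itemize}
This gives condition (1). Condition (2) follows from $m_0+m_k>0$. For (3), normalize the family along the orbit closure of $q_z$. A dangling component at $q_z$ becomes a family of genus zero curves. Its central fibre is irreducible because $\omega$ is ample, and so it contains a smooth attracting point with the same $a_z$.

The weight of $\omega$ is $\pm a_zm_k$ at $z$ and zero at all other fixed points. This proves assertion (2) of the lemma. By localization, each branch at $z$ contributes $\pm a_zm_k^2$ to $\kappa_0$. The divisor $12\lambda-\kappa_0$ is cut out by the product of the local discriminants. The discriminant at $z$ has weight $\pm a_zk(k+1)$ for odd $k$, and twice this for even $k$. At a node, its weight is the sum of the weights of the two branches. The weights of all branches add up to zero, so we may replace the nodal terms by $\mp a_z$ for each branch at $z$. It follows that $z$ contributes $\pm a_zh^2$ to $\lambda$ if $k=2h$, and $\pm a_zh(h+1)/2$ if $k=2h+1$. This proves assertion (1).

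Conversely, take a test pair. Normalize $Y$ at $Q$ and at the boundary nodes of the pieces. This gives the compactified pieces and a remainder $Y'$. Degenerate each compactified piece to $y^2=x^{k+1}$ by scaling, with weight one on its branches. Degenerate $Y'$ by blowing up, in the central fibre of $Y'\times\Aff^1$, the points over $Q$.

Along each section over a point $q\in Q$, the resulting surface has coordinates $(s/t,t)$, where $s$ is a local parameter on the normalization. The Rees algebra of the order filtration of $\cO_{Y,q}$ therefore reglues these sections to a constant $A_k$-singularity. Reglue the nodes as well.

By conditions (2) and (3), $\omega$ is nef on the new central fibre, and has degree zero only on lines with two nodes. Contracting these lines gives the required test configuration.
\end{proof}

\section{Hodge lattices}\label{S:lattices}

The purpose of this section is to express the height of $L$ in terms of the Hodge lattice, and to extend it to a convex function on all lattices.

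\subsection{Heights}
Let $\mathbb K=\bigcup_N\CC((t^{1/N}))$, with valuation ring $R$ and $\log|t|=-1$. All the objects over $R$ that we use descend to a discrete valuation ring. A \emph{smoothing} of $X\in\cX_n$ is an $R$-point of $\cX_n$ with special fibre $X$ and smooth generic fibre. A pointed curve over $\mathbb K$ is \emph{generic} if it dominates $\cM_{g,n}$. Every point of an irreducible variety is the centre of a dominant $R$-point. Thus generic smoothings exist, and valuative criteria can be tested on them.

Fix a smooth pointed curve $(C,p_1,\dots,p_n)$ over $\mathbb K$. We use its Berkovich space over the completion of $\mathbb K$; see \cite{BPR}. On a normal model with reduced special fibre, the components are points of type $2$. The \emph{tube} of a closed point is its preimage under reduction, and the ends of the tube correspond to the branches at that point.

Let $\Gamma$ be the skeleton of the unpointed stable model, and let $A$ be the distance to $\Gamma$. For a differential $\eta$, let $T_\eta(\zeta)$ be its logarithmic norm at a component $\zeta$, measured against a generator of the dualizing sheaf. We need the following standard facts \cite{BN,Co}.
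\begin{enumerate}
\item[(F1)] The logarithmic norm of $\eta$ on the stable model is $T_\eta+A$.
\item[(F2)] The slope of $T_\eta$ leaving $\zeta$ along a branch is $m$ if and only if the rescaled reduction of $\eta$ has a pole of order $m+1$ on that branch.
\item[(F3)] For regular $\eta$, the sum of the slopes of $T_\eta$ along $\Gamma$ leaving $\xi\in\Gamma$ is the number of zeros of $\eta$ retracting to $\xi$, minus $2g(\xi)-2+\operatorname{val}(\xi)$.
\item[(F4)] The residues of $\eta$ at the ends of a tube on which it is regular add up to zero. On an annulus, $\log|\operatorname{Res}\eta|\le T_\eta$ at each point of the skeleton. At an end where the rescaled reduction has a simple pole, $\log|\operatorname{Res}\eta|$ is the value of $T_\eta$ at the component.
\end{enumerate}

For an $R$-lattice $\Lambda\subset H^0(C,\omega_C)$, put
\[
u=u_\Lambda=\max\Bigl(0,\ \max_{\eta\in\Lambda}T_\eta+A\Bigr).
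\]
This function is piecewise linear with integer slopes. On a sufficiently large semistable model, $\Lambda$ and the dualizing sheaf of the stable model together generate a semiample line bundle $\cL$. Its norm is $\log\|\eta\|=T_\eta+A-u$. We view its multidegree as a measure $\mu$ of mass $2g-2$. The \emph{saturation} of $\Lambda$ is $H^0(\cL)$, which has the same function $u$.

If $\ell_0$ is a reference lattice in a $\mathbb K$-line, we say that $t^{-a}\ell_0$ has \emph{height} $a$. Our references are the lattices of $\kappa_0$, $\lambda$ and $\omega_i$ given by the stable model, and the last of these serves for every $\psi_i^I$. Let $\deg\Lambda$ be the height of $\det\Lambda$, and let $E(\Lambda)$ be the height of $\langle\cL,\cL\rangle$. For $\Lambda'\subset\Lambda$ and $y=u_\Lambda-u_{\Lambda'}\ge0$, expanding the intersection product gives
\begin{equation}\label{E:gain}
E(\Lambda)-E(\Lambda')=2\int y\,d\mu+\int|y'|^2.
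\end{equation}
The second integral is taken over the dual graph with its length measure.

We call $\Lambda$ \emph{good} if it is the Hodge lattice of a model of $C$ in $\cX_0$. By Proposition \ref{P:tower}, such a model extends uniquely to a pointed model in $\cX_n$. Let $d_i^I\ge0$ be the height of $\psi_i^I$ on the stable pointed model.

\begin{lemma}\label{L:discs}
On a model in $\cX_n$ with Hodge lattice $\Lambda$, the height of $\psi_i^I$ is $\max(u(p_i),d_i^I)$. Moreover:
\begin{enumerate}
\item $d_i^I<u(p_i)$ if and only if $p_i$ is carried by an arm that carries no other marking in $I$;
\item $d_i^I>u(p_i)$ if and only if $p_i$ shares a rational tail with another marking in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Forget the markings outside $I$; this does not affect the conditions in (1) and (2). The cotangent lattice is generated by $dz$, where $z$ is a coordinate on the residue disc of $p_i$. On the stable model, this disc is the largest open disc around $p_i$ that avoids the other markings. So the height is at least $d_i^I$, with strict inequality exactly when the residue disc is not the largest one.

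Let $Z$ be the component containing $p_i$, and let $Z^\circ\subset Z$ be the complement of the singular points and the other markings. If $Z^\circ\cong\Aff^1$, its tube is a closed disc, so the residue disc is not the largest one.

Conversely, suppose it is not the largest one. Then $Z$ bounds a closed disc $|z|\le1$ that contains $p_i$ and no other marking. By the maximum principle, sections of $\omega(\sum_{j\ne i}p_j)^m$ restrict on $Z$ to polynomials times $dz^m$. These sections generate the sheaf for large $m$, and a generator has a pole at each point outside $Z^\circ$. Hence $Z^\circ\cong\Aff^1$.

In this case $p_i$ is not a base point of $\omega$. Otherwise $h^0(\cO(p_i))\ge2$ on the special fibre, which would force $Z$ to be attached by a node, contrary to ampleness. So $\Lambda$ generates the cotangent lattice. This proves the formula and (1). Taking $I=\{i\}$ shows that $\omega_i$ has height $u(p_i)$, so (2) follows from \eqref{E:psi}.
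\end{proof}

Apply the lemma to a single arbitrary point of $C(\mathbb K)$. It shows that the dualizing sheaf of a model in $\cX_0$ has the same norm as $\cL$. Hence a good lattice is saturated, its model is the ample model of $\cL$, and $\kappa_0$ has height $E(\Lambda)$.

In particular, the model is determined by $\Lambda$. So the frame bundle $P\to\cX_n$ of the Hodge bundle $\EE$ is separated. As its diagonal is affine, $P$ is a Deligne--Mumford stack.

Put $d_{ij}=d_i^{\{i,j\}}$ and $d_i=\max_jd_{ij}$. Let $d_i'$ and $d_i''$ be the two largest entries of the list $0,0,d_{i1},\dots,d_{i,i-1}$. For an arbitrary lattice, define
\begin{align*}
\Psi(\Lambda)&=\sum_i\frac\tau3\bigl(\max(u(p_i),d_i')+\max(u(p_i),d_i'')\bigr)+\sum_i\Bigl(b_i-\frac23\tau\Bigr)\max(u(p_i),d_i),\\
F(\Lambda)&=E(\Lambda)+\Psi(\Lambda)-c\deg\Lambda.
\end{align*}

\begin{lemma}\label{L:Psi}
If $\Lambda$ is good, then $F(\Lambda)$ is the height of $L$. Under a small variation of $\Lambda$, the following hold.
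\begin{enumerate}
\item If $u(p_i)$ increases by $\eps$ at all markings of a leg, their terms in $\Psi$ increase by $\eps$ times the weight of the leg.
\item If $u(p_i)$ decreases by $\eps$ at all markings carried by an arm, their terms decrease by $\eps$ times the weight of the arm. The terms of a marking carried by no arm do not decrease.
\end{enumerate}
\end{lemma}

\begin{proof}
The rational tails containing $p_i$ are nested. By \eqref{E:psi} and Lemma \ref{L:discs}, $\max(u(p_i),d_i)$ is therefore the height of $\psi_i$. In the first sum, the height of $\delta_{0,S}$ is counted zero times for the first element of $S$, once for the second, and twice for each later one. The total is $2|S|-3$, which is its coefficient in $2\psi-3\drat$. This proves the first assertion.

In (1), the terms that move are those whose constant is at most $u(p_i)$. In (2), they are those whose constant is less than $u(p_i)$. By Lemma \ref{L:discs}, in either case they comprise two terms of the first sum for the first marking and one for the second marking. The term in the second sum moves exactly when there is only one marking. The coefficients add up to $b_i$ for a single marking and to $\tau$ otherwise.
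\end{proof}

\subsection{A nef compactification}
Let $G=\GL_g$, and let $P^\circ\subset P$ be the variety of framed smooth curves. Let $Z$ be a projective $G$-variety containing $P^\circ$ as a dense open set. A basis of $\Lambda$ gives a $\mathbb K$-point of $P^\circ$, and so an $R$-point of $Z$. Each linearized $\mathbb Q$-line bundle on $Z$ thus defines a height function on lattices.

\begin{proposition}\label{P:Z}
There is such a normal $Z$ with a nef linearized $\mathbb Q$-line bundle $N$ whose height is $F$. Each of $\kappa_0$, $2\psi-3\drat$ and $\psi_i$ likewise has a nef extension to $Z$ with the correct height on good lattices. Moreover, $Z$ carries an ample linearized line bundle $B$ with a nonzero invariant section.
\end{proposition}

\begin{proof}
Start from the coarse space $Z_0$ of the projective completion of $\operatorname{Hom}(\CC^g,\EE)$ over $\SM_{g,n}$. We modify it by equivariant blow-ups outside $P^\circ$.

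On the universal unpointed stable curve, the frame gives $g$ rational sections of $\omega$. After a blow-up, they and $\omega$ generate a line bundle $\cL$. It is a quotient of $\omega\oplus\cO^g$, so it is nef. Flatten the blown-up family by taking the closure of $P^\circ$ in the relative Hilbert scheme. Then $\langle\cL,\cL\rangle$ is nef and has height $E$.

Evaluating the frame at $p_i$ gives a map $P^\circ\to\PP^{g-1}$. Once this map is resolved, $\cO(1)$ is nef and has height $\max_{\eta\in\Lambda}(T_\eta+A)(p_i)$. The constants $d_{ij}$ are the heights of nef classes pulled back from $\M_{g,n}$.

The maximum of the heights of two nef extensions of the same bundle is again the height of a nef extension. Indeed, after taking powers and blowing up, their sum as subsheaves is a line bundle quotient of their direct sum. All terms of $\Psi$ are obtained by such sums and maxima, since the sum of the two largest entries of a list is the maximum of the pairwise sums. The term $\deg\Lambda$ comes from a character of $G$.

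Finally, $Z_0$ has an ample invariant divisor whose support contains $Z_0\smallsetminus P^\circ$: add the determinant divisor, the divisor at infinity, and a suitable divisor from $\M_{g,n}$. Write $Z\to Z_0$ as the blow-up of an invariant ideal that is trivial on $P^\circ$. A large multiple of this divisor, minus the exceptional divisor, defines $B$.
\end{proof}

Take a basis $\eta_j$ of $\Lambda$ and rational weights $r_j$. They define a rational one-parameter subgroup $\chi$ of $G$ and a ray
\[
\Lambda_\eps=\langle t^{-\eps r_j}\eta_j\rangle,\qquad \eps\ge0.
\]
Every lattice lies on such a ray. Since $N$ is a limit of ample classes, $F(\Lambda_\eps)$ is convex in $\eps$. It is linear for small $\eps$. Its initial slope $\operatorname{wt}(z,\chi)$ is the Hilbert--Mumford weight of $N$ at the reduction $z\in Z$ of $\Lambda$.

\section{Local description of the minimizers}\label{S:local}

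This section contains the main step of the proof. The markings play no role until the final corollary.

\begin{theorem}\label{T:descent}
Let $g\ge4$ and $c<3$. Suppose that
\begin{equation}\label{E:low}
E(\Lambda)-E(\Lambda')\le c\,(\deg\Lambda-\deg\Lambda')\qquad\text{for all }\Lambda'\subset\Lambda.
\end{equation}
Then the saturation of $\Lambda$ is good.
\end{theorem}

\subsection{Notation for the proof}
Let $Y$ be the ample model of $\cL$. It is normal, its special fibre is reduced, and its components form the support of $\mu$. We have $\cL=\omega_Y(D)$, where the vertical divisor $D$ has value $u-A$ at each component.

Call a closed point $q\in Y$ \emph{special} if $u>0$ on its tube. On every other tube, $u=0$. At a special point, $\cL$ is generated by some $\eta_0\in\Lambda$, so $\Lambda$ defines a morphism $\varphi$ to $\PP^{g-1}$ near $q$. To each branch at $q$ we attach three numbers:
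\begin{itemize}
\item $\ord\varphi$, the least order of a function $\eta/\eta_0$ vanishing at $q$, for $\eta\in\Lambda$;
\item $\sigma$, the slope of $u$ into the tube if $u=0$ on the component, and $\infty$ otherwise;
\item $m$, the slope of $T_{\eta_0}=u-A$ into the tube.
\end{itemize}
The \emph{order} of the branch is $\min(\ord\varphi,\sigma)$.

A point $\zeta\notin\Gamma$ of type $2$ bounds a closed disc, and we let $e(\zeta)$ be the $\mu$-mass of this disc. Off $\Gamma$, the measure $\mu$ is the Laplacian of $u$. Hence the slopes of $u$ and of $u-A$ from $\zeta$ towards $\Gamma$ are $e(\zeta)$ and $e(\zeta)+1$. In particular, on a component off $\Gamma$, the point in the direction of $\Gamma$ is special.

We record a consequence of the residue theorem.
\begin{itemize}
\item[(R)] Suppose a special point has exactly two branches, on components $\zeta_1,\zeta_2$ with slopes $m_1\ge0$ and $m_2$. If $\ord\varphi=1$ on the first, then $D(\zeta_2)\ge D(\zeta_1)$. If equality holds, then $m_2\ge m_1$.
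\end{itemize}
To see this, choose $f$ of order one on the first branch and apply (F2) and (F4) to $f^{m_1}\eta_0$.

We will apply \eqref{E:low} to $\Lambda'=\langle t^{\eps r_j}\eta_j\rangle$, with $r_j\ge0$ and $\eps$ small. The function in \eqref{E:gain} is then
\begin{equation}\label{E:y}
y=\min\bigl(u,\ \min_j(\eps r_j-\log\|\eta_j\|)\bigr).
\end{equation}
We call $\eps^{-1}$ times the right side of \eqref{E:gain} the \emph{gain}. By \eqref{E:low}, the gain is less than $3\sum r_j$.

\subsection{Proof of Theorem \ref{T:descent}}

\subsubsection*{Step 1: the orders of all branches at special points with a given image under $\varphi$ add up to at most $2$}
Give weight $0$ to the sections vanishing at that image and weight $1$ to a complementary section. Along a branch of order $o$, the function $y$ rises from $0$ to $\eps$ with slope $o$. So that branch contributes $o$ to the gain, which is less than $3$.

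\subsubsection*{Step 2: each connected component $Y'$ of the subcurve where $D$ is maximal contains a component with $u=0$}
Put $a=\max D$. Multiplication by $t^a$ maps $\cL$ into $\omega_Y$. Near $Y'$, its reduction vanishes exactly on the components outside $Y'$. It therefore gives an injection
\begin{equation}\label{E:inj}
\cL|_{Y'}\hookrightarrow\omega_{Y'}.
\end{equation}

Suppose that $u>0$ on all components of $Y'$. Then all points of $Y'$ are special, and $\Lambda$ generates $\cL'=\cL|_{Y'}$. Let $d=\deg\cL'$, and let $h\ge2$ be the dimension of the image of $\Lambda$ in $H^0(\cL')$. The injection \eqref{E:inj} and a general section of $\cL'$ give an exact sequence
\[
0\to\cO_{Y'}\to\cL'\oplus(\omega_{Y'}\otimes\cL'^{-1})\to\omega_{Y'}\to0.
\]
Together with Riemann--Roch, this gives Clifford's inequality $d\ge2h-2$.

Give weight $0$ to the sections vanishing on $Y'$ and weight $1$ to $h$ complementary sections. Then $y=\eps$ on $Y'$. If $y=\eps$ on all components, the gain is at least $4g-4\ge3g\ge3h$, which is impossible. So $y=0$ on some component, and the gain is at least $2d+1$. From
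\[
4h-3\le2d+1<3h
\]
we get $h=d=2$. Thus $Y'$ maps with degree two onto a line, and it meets another component. Over the image of a meeting point, the orders add up to at least $3$. This contradicts Step 1.

\subsubsection*{Step 3: two excluded configurations}
Let $q$ be a special point with a branch on which $u=0$. We claim that neither of the following can occur.
\begin{enumerate}
\item[(a)] The point $q$ has type $A_{2h}$ with $h\ge3$, and $\sigma\ge6$.
\item[(b)] The point $q$ has type $A_{2h+1}$ with $h\ge3$, and $\sigma\ge3$ on the given branch. The other branch points towards $\Gamma$ from a component $\zeta\notin\Gamma$, with $e(\zeta)\ge3$ or $e(\zeta)>\mu(\zeta)$.
\end{enumerate}
Write the singularity as $x_2^2=x_1^{k+1}$. Filter the sections by their order $i\le3$ in $\CC[[x_1,x_2]]/(x_2,x_1^3)$, and assign weight $3-i$. The total weight is at most $6$.

In case (a), $y$ rises from $0$ to $3\eps$ within distance $\eps/2$. The gain is at least $18$, a contradiction.

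In case (b), $y$ rises from $0$ to $3\eps$ within distance $\eps$ on the given branch, which contributes at least $9$. By Step 1, order $1$ occurs. Let $j\in\{1,2\}$ be the largest order below $3$ that occurs, so that the total weight is $4+j$. Then $\mu(\zeta)\ge j$ and $e(\zeta)>j$.

On the second branch, $y$ also reaches $3\eps$ within distance $\eps$. Indeed, if $u(\zeta)=0$, then $\mu(\zeta)=e(\zeta)$, so that branch has $\sigma=e(\zeta)\ge3$. If $y(\zeta)=0$, the second branch contributes at least $9$. Otherwise $y(\zeta)=(3-j)\eps$, and we count three contributions:
\begin{itemize}
\item the branch gives at least $j^2$;
\item mass $j$ at $\zeta$ gives $2j(3-j)$;
\item one further unit of mass in the disc, together with the path to it, gives at least $3-j$.
\end{itemize}
These add up to $7$ for $j=1$ and $9$ for $j=2$. The whole gain is therefore at least $16$ or $18$, respectively. In both cases it is at least $3(4+j)$, a contradiction.

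\subsubsection*{Step 4: some component lies on $\Gamma$}
Suppose not. Then $\Gamma$ lies in the tube of one special point $q$, which has one or two branches by Step 1. Their masses $e_i=m_i-1$ add up to $2g-2$. Since $D$ decreases away from $\Gamma$, it is maximal only on components through $q$.

Suppose there are two branches with different values of $D$. Let $Y'$ be the component with the larger value. By Step 2, $u=0$ on $Y'$, so $Y'$ is smooth and rational away from $q$. By \eqref{E:inj}, its arithmetic genus is at least $2$. Hence $\ord\varphi\ge2$ on its branch, and Step 1 gives $\sigma=1$. But then the $2$- and $3$-canonical sections of the stable model, divided by powers of $\eta_0$, give functions of orders $2$ and $3$ on this branch. So $Y'$ has genus at most one, a contradiction.

Thus $D$ is constant near $q$, and $Y$ is Gorenstein at $q$. By Step 2, $u=0$ on some branch.

If there is one branch, then $\sigma=2g-2\ge6$, so $\ord\varphi\le2$. By (F2) the conductor exponent is $2g$, so $q$ has type $A_{2g}$. This is case (a).

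If there are two branches, the one with larger mass has $\sigma\ge3$, and hence $\ord\varphi=1$. By (R), $m_1=m_2=g$. So $\ord\varphi=1$ on both branches, and $q$ has type $A_{2g+1}$. This is case (b).

\subsubsection*{Step 5: $D=0$}
Step 2 gives $D\le0$. On $\Gamma$ we have $D=u\ge0$, so $D=u=0$ on the components lying on $\Gamma$.

Let $\zeta\notin\Gamma$ be a component with no other component between it and $\Gamma$. Let $\xi\in\Gamma$ be its retraction, and put $e=e(\zeta)$ and $a=A(\zeta)>0$. Let $q$ be the point of $\zeta$ in the direction of $\Gamma$, and let $\Omega$ be its tube. Since $u(\xi)\ge ea>0$, the point $\xi$ is not a component, so $\xi\in\Omega$.

By Step 4, $\Omega$ has an end on $\Gamma$. Denote the slope at that end by $m'\ge1$; there $\sigma=m'$. By Step 1, this end and $\zeta$ give the only branches at $q$, and both have order one.

We claim that $\ord\varphi=1$ at the end on $\Gamma$. Suppose not, so that $m'=1$. Exactly $e$ zeros of $\eta_0$ retract to $\Gamma\cap\Omega$, all of them to $\xi$. Summing (F3) gives $m'+e=2g(\Omega)-1$. So $e$ is even and $e\ge2$. Hence $\ord\varphi=1$ on the branch of $\zeta$, and there is a function $f$ of order one on that branch with $|f|<1$ on $\Omega$.

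Follow $\Gamma$ into $\Omega$ up to the first point $\xi'$ that is a vertex of the stable graph or equals $\xi$. Along this edge $T_{\eta_0}$ starts at $0$ and has slope one. On the rest of $\Gamma\cap\Omega$ it is superharmonic away from $\xi$, by (F3). By the minimum principle,
\[
T_{\eta_0}(\xi')\ge T_{\eta_0}(\xi)\ge ea.
\]

Let $\xi''$ be an interior point of the edge, of type $2$. The part of $\Omega$ beyond $\xi''$ has positive genus, so $f$ does not embed it in a disc. After subtracting a constant, we may assume that $f$ has at least two zeros there. The outward slope of $\log|f|$ at the end $\zeta$ is one, so its outward slope at $\xi''$ is at least one. By convexity along the edge, $\log|f(\xi'')|\le-T_{\eta_0}(\xi'')$.

Now apply (F4) to $f^{e+1}\eta_0$, and let $\xi''$ tend to $\xi'$. We obtain
\[
-a\le D(\zeta)\le-e\,T_{\eta_0}(\xi')\le-e^2a.
\]
This contradicts $e\ge2$ and proves the claim.

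By (R), $D(\zeta)=0$. Then $u(\zeta)=a>0$, so $\ord\varphi=1$ on both branches. Thus $q$ has type $A_{2h+1}$ with $h=m'=e+1$. If the disc bounded by $\zeta$ contained another component, we would have $e>\mu(\zeta)\ge1$, which is case (b). So every component off $\Gamma$ is of the kind just treated, and $D=0$.

\subsubsection*{Step 6: conclusion}
We now know that $\omega_Y=\cL$ is ample. The tube of a non-special point is bounded by points of $\Gamma$ and contains no vertex of the stable graph. Such a point is therefore smooth or a node.

Special points with a branch pointing towards $\Gamma$ from outside were treated in Step 5. The remaining points of components off $\Gamma$ are smooth, since their tubes are discs.

At any other special point, $Y$ is Gorenstein and each branch has conductor exponent $m+1=\sigma+1$. The multiplicity of a branch is at most $\ord\varphi$ and at most $\sigma+1$. If it equals $\sigma+1$, then the maximal ideal restricts into the conductor on this branch. By $(*)$ and the Gorenstein condition, the point is then a node or an ordinary cusp. Otherwise the multiplicity of each branch is at most its order, and the point has multiplicity at most two by Step 1.

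Hence $Y$ is a model in $\cX_0$, with Hodge lattice $H^0(\cL)$. \qed

\begin{corollary}\label{C:min}
Let $\Phi(\Lambda)$ be a non-decreasing function of $u_\Lambda$. Every lattice minimizing $F+\Phi$ is good.
\end{corollary}

\begin{proof}
Both $\Psi$ and $\Phi$ are non-decreasing in $u$, so a minimizer satisfies \eqref{E:low}. It is saturated because $c>0$.
\end{proof}

\section{The numerical criterion}\label{S:criterion}

We now match Definition \ref{D:stable} with the minimizers of $F$. Fix $X\in\cX_n$ with core $Y$, a smoothing of $X$ with Hodge lattice $\Lambda$, and the reduction $z\in Z$ of $\Lambda$.

\begin{theorem}\label{T:criterion}
The curve $X$ is $v$-stable if and only if $\Lambda$ minimizes $F$.
\end{theorem}

Let $x\in P$ be the framed curve $X$. In any compactification of the coarse space of $P$, the reduction of $\Lambda_\eps$ for small $\eps>0$ is the limit of $x$ under $\chi$. So $\Lambda_\eps$ is good for all small $\eps$ exactly when a multiple of $\chi$ defines a test configuration of $Y$. Every test configuration arises in this way, by trivializing its Hodge bundle equivariantly. For a test configuration, Lemmas \ref{L:test} and \ref{L:Psi} give
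\begin{equation}\label{E:weight}
\operatorname{wt}(z,\chi)=\sum_{a\ge1}\Bigl(\sum_{H\in\cH_a}w(H)-\sum_{q\in Q_a}w(q)\Bigr).
\end{equation}
Most rays do not come from test configurations. We first treat the rays of sublattices by hand.

\begin{lemma}\label{L:lower}
If $X$ is $v$-stable, then $\operatorname{wt}(z,\chi)\ge0$ whenever all weights of $\chi$ are non-positive.
\end{lemma}

\begin{proof}
Let $q\in Y$ have type $A_{2h}$ or $A_{2h+1}$, with $h\ge1$. Apply \eqref{E:stable} to $Q=\{q\}$ and the dangling components at $q$, each of which has $w(H)\le1$. Since $c<3$, we have
\[
w_{2h}>h^2-4h+1,\qquad w_{2h+1}>h(h-3)/2.
\]
As $g\ge4$, not all branches at $q$ dangle. Moreover, either none dangles and $q$ has type $A_k$ with $k\le6$, or one dangles and $k\in\{5,7\}$.

Write $q$ as $x_2^2=x_1^{k+1}$, and map $H^0(\omega_Y)$ to $\omega_{Y,q}/(x_2,x_1^h)\cong\CC[x_1]/(x_1^h)$. The sum of these maps over all $q$ is surjective, because its kernel is the space of regular differentials on the seminormalization. Two flags always have a common adapted basis. So a basis adapted to $\chi$ can be chosen to contain distinct elements $\eta_{q,i}$, for $0\le i<h$, of order exactly $i$ in this quotient. Let $-r_i\le0$ be the weight of $\eta_{q,i}$.

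By Lemma \ref{L:discs}, $u$ is positive only over the points $q$ and over dangling components. It therefore suffices to show that the rate of decrease of $E+\Psi$ coming from $q$ and its dangling component is at most $c\sum r_i$. We bound the contributions separately, using \eqref{E:gain} and \eqref{E:y}.

A branch that does not dangle contributes twice the area under its Newton polygon. This polygon lies on or below the points $(o_i,r_i)$ and $(m_k,0)$, where $o_i=2i$ for even $k$ and $o_i=i$ for odd $k$. So its area is bounded by any trapezoidal sum that uses the two endpoints and some of the interior points.

A dangling component contributes Mumford's multiplicity for the induced filtration of $H^0(\PP^1,\cO(h-1))$ \cite[\S2]{Mu}. The monomials $\eta_{q,i}^a\eta_{q,i+1}^{m-a}$ give a basis in each degree $m$, so this multiplicity is at most $\sum_{i<h-1}(r_i+r_{i+1})$.

By Lemma \ref{L:Psi}, the markings over $q$ contribute at most $b(q)r_0$. Those over a dangling piece $H$ contribute at most $b(H)r_{h-1}$, because $\eta_{q,h-1}$ has no zero on $H$.

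Each choice of trapezoidal sums thus bounds the rate by a linear form in $r$. At $r_i=m_k-o_i$, every such form exceeds $c\sum r_i$ by exactly $w(q)$, or by $w(q)-w(H)$ in the dangling case. This excess is non-positive by stability. Hence it is enough to find a convex combination of the forms in which $r_1,\dots,r_{h-1}$ all have coefficient $c$. The coefficient of $r_0$ is then at most $c$.

There is nothing to check for $h=1$. Otherwise, with $b=b(H)$, the following coefficients are available.
\[
\begin{array}{l|l}
A_4&0,\ 3\\
A_5&0,\ 4\\
A_6&(0,0),\ (4,3),\ (0,5)\\
A_5\text{ dangling}&1+b,\ 3+b\\
A_7\text{ dangling}&(2,1+b),\ (5,1+b),\ (2,4+b)
\end{array}
\]
In the first three rows, the convex hull contains $c$ or $(c,c)$ because $0<c<3$. In the fourth, stability gives $7+b\le3c$, so $1+b<c$. In the fifth, it gives $17+b\le6c$, so $c>2>1+b$, and $(c-2)+(c-1-b)<3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:criterion}]
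If $\Lambda$ is a minimizer, then all weights are non-negative. By \eqref{E:weight} and the last assertion of Lemma \ref{L:test}, $X$ is $v$-stable.

Conversely, suppose that $X$ is $v$-stable and $\Lambda$ is not a minimizer. By convexity, some weight is negative. Up to conjugation, the restrictions of $\operatorname{wt}(z,\cdot)$ to the maximal tori of $G$ form a finite set of rational piecewise linear functions. By Lemma \ref{L:lower}, they are bounded below on the region $\max r_j\le1$. So $\operatorname{wt}(z,\cdot)$ attains a minimum $-\theta<0$ on this region, at a rational $\chi$ with $\max r_j=1$.

Define
\[
\Phi(\Lambda')=\theta\cdot\min\{a\ge0:t^a\Lambda'\subset\Lambda\}.
\]
Since $\Lambda$ is saturated, this equals $\theta\max(0,\sup(u_{\Lambda'}-u_\Lambda))$, which is non-decreasing in $u_{\Lambda'}$. Along each ray from $\Lambda$, it is linear with slope $\theta\max(0,\max r_j)$. Hence $\Lambda$ minimizes $F+\Phi$, and so does $\Lambda_\eps$ on the ray of $\chi$ for small $\eps$.

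By Corollary \ref{C:min}, these lattices are good. So a multiple of $\chi$ is a test configuration of negative weight, which contradicts \eqref{E:weight}.
\end{proof}

\section{Existence and projectivity of the good moduli spaces}\label{S:existence}

In this final section, we show that $v$-stability is detected by sections of $L$. We then verify the valuative criteria of \cite{AHH} on the complement of each zero divisor.

\subsection{Sections of $L$}
Sections of multiples of $L$ extend from $\SM_{g,n}$ to $\cX_n$ by normality. If $s\in H^0(mL)$ and $\Lambda$ is good, then
\begin{equation}\label{E:section}
\tfrac1m\log|s(C)|\le F(\Lambda),
\end{equation}
with equality exactly when $s$ does not vanish at the special fibre.

\begin{proposition}\label{P:sections}
The section ring of $L$ is finitely generated, and $F$ has a minimizer for every generic $C$. A curve in $\cX_n$ is $v$-stable if and only if some section of a positive multiple of $L$ is nonzero there.
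\end{proposition}

\begin{proof}
A smooth non-hyperelliptic curve has no pieces, so it is $v$-stable. By Theorem \ref{T:criterion} and the Hilbert--Mumford criterion, a general point of $Z$ is semistable for the ample class $N+\eps B$, for every rational $\eps>0$.

Let $C$ be generic, and let $h_B$ be the height of $B$. By semistable reduction in GIT, there are a lattice $\Lambda^\eps$ with semistable reduction and an invariant section $s_\eps$ of $m(N+\eps B)$ such that
\begin{equation}\label{E:approx}
\tfrac1m\log|s_\eps(C)|=(F+\eps h_B)(\Lambda^\eps)=\min(F+\eps h_B).
\end{equation}
Only finitely many semistable loci occur \cite{DH}. So one lattice serves for a sequence $\eps\to0$, and it minimizes $F$. Since $B$ has an invariant section, $h_B$ is bounded below. Hence \eqref{E:approx} is at least $\min F-O(\eps)$.

Restrict to the frame bundle of $\SM_{g,n}$, over which $Z\to Z_0$ is an isomorphism in codimension one. Then $s_\eps$ gives a section of $m(L+\eps B')$, for a fixed class $B'$. So $L$ is pseudo-effective. The same argument applies with $c$ replaced by any $c'\in(c,3)$.

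The class $L+c\lambda$ is ample. Indeed, by \eqref{E:L} and Proposition \ref{P:Z}, it is a positive multiple of $\kappa=\kappa_0+\psi-\drat$ plus a nef class. Hence $L$ is big.

On the coarse space, $D(v)$ is the sum of a klt log canonical divisor and a nef divisor. Since it is big, $(1+\eps)D(v)$ is $\mathbb Q$-linearly equivalent to a klt log canonical divisor for small $\eps$. Its section ring is therefore finitely generated \cite{BCHM}.

Choose $a>0$ such that $L-aB'$ is effective. Multiplying powers of $s_\eps$ by powers of a fixed section of a multiple of $L-aB'$ gives sections $s$ of multiples of $L$ with
\[
\tfrac1m\log|s(C)|\ge\min F-O(\eps).
\]
By finite generation, the supremum of the left side over all sections is attained. So \eqref{E:section} is an equality for some $s$ exactly when $\Lambda$ is a minimizer. The last assertion now follows from Theorem \ref{T:criterion}, applied to a generic smoothing.
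\end{proof}

Fix $0\ne s\in H^0(mL)$. By \eqref{E:section} and Corollary \ref{C:min}, we have $\frac1m\log|s(C)|\le F(\Lambda)$ for every lattice on a generic curve. So $s$ extends to an invariant section of $mN$ on $Z$.

Let $W$ be the normalization of the closure of $P^\circ$ in $Z\times P$. The projection $W\to P$ is proper and surjective. The classes of Proposition \ref{P:Z} agree on $W$ with their counterparts on $P$, since their heights agree.

We use the subscript $s$ for the locus where $s\ne0$, and write $\cM_s=(\cX_n)_s$. A lattice on a generic curve whose reduction lies in $Z_s$ is a minimizer, and hence good. Therefore
\begin{equation}\label{E:proper}
W_s\to Z_s\quad\text{is proper.}
\end{equation}

\subsection{Families of degree zero}
Let $\mathcal E$ be a semistable bundle of rank $g$ and degree zero on a smooth complete curve. The bundles associated to $\mathcal E$ by representations of $G$ are again semistable of degree zero. It follows that a nef linearized class on $Z$ induces a nef class on the associated fibre bundle $Z_{\mathcal E}$.

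\begin{lemma}\label{L:zero}
Let $\pi\colon X\to S$ be a family in $\cX_n$ over a smooth complete curve. Suppose that $\EE$ is semistable of degree zero and $\deg L=0$. Then all fibres are isomorphic. If $\EE$ is trivialized, they are isomorphic as framed curves.
\end{lemma}

\begin{proof}
After a finite cover, we may lift the family to $[W/G]$. By the remark above, $\kappa_0$, $2\psi-3\drat$ and the $\psi_i$ have non-negative degree. By \eqref{E:L}, all these degrees vanish, so $\deg\kappa=0$.

The same remark, applied to $\psi_{n+1}$ on $\cX_{n+1}$, shows that $\mathcal A=\omega_{X/S}(\sum p_i)$ is nef. We have $\mathcal A^2=0$, and for large $j$ the bundle $\pi_*\mathcal A^j$ has degree $\binom j2\deg\kappa+\deg\lambda=0$.

This bundle is semistable. Otherwise it would have a line subbundle of positive degree after a finite cover. Then $j\mathcal A$ minus a positive multiple of a fibre would be effective on a component of $X$, giving $\mathcal A^2>0$.

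Semistable bundles of degree zero carry flat connections that are functorial and compatible with tensor products \cite[\S3]{Si}. The multiplication maps of the bundles $\pi_*\mathcal A^j$, their evaluations at the markings, and multiplication by the frame are therefore horizontal. So the family is locally constant.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proposition}\label{P:gms}
The stack $\cM_s$ has a separated good moduli space $M'_s$.
\end{proposition}

\begin{proof}
A stack of finite type over $\CC$ with affine diagonal has a separated good moduli space if it is $\Theta$-reductive and S-complete \cite[Theorem A]{AHH}. Both conditions ask that certain $\Gm$-equivariant families over a punctured regular surface extend over the puncture. They may be tested on surfaces essentially of finite type over $\CC$. The Hodge bundle extends over the puncture, and isomorphisms extend because the diagonal is affine. It thus suffices to extend a morphism $S\smallsetminus0\to P_s$, where $S$ is a regular local surface.

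Choose a normal alteration $S'\to S$ such that the morphism lifts to $W_s$ over $S\smallsetminus0$ and the induced map to $Z$ extends to $S'$. The divisor of $s$ on $S'$ is effective, exceptional and relatively nef. By the negativity lemma, it is zero. By \eqref{E:proper}, after a further finite cover we obtain a morphism $S'\to P_s$.

This morphism contracts every exceptional curve, by Lemma \ref{L:zero}. So the map to the coarse space of $P_s$ extends over $S$. The extension lifts to $P_s$ by purity \cite[Lemma 2.4.1]{AV}.
\end{proof}

\begin{proposition}\label{P:affine}
The space $M'_s$ is the affine open subset $\{s\ne0\}$ of $\M_{g,n}(v)$.
\end{proposition}

\begin{proof}
Call this open subset $M_s$. Its coordinate ring is $H^0(\cM_s,\cO)=H^0(M'_s,\cO)$, so it suffices to show that $M'_s\to M_s$ is finite. This morphism is proper, because $M'_s$ is separated and every generic curve over $\mathbb K$ has a $v$-stable model. It remains to show that $M'_s$ contains no complete curve. We use the Harder--Narasimhan filtration, in the manner of \cite{HL}.

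Suppose there is such a curve. It is the image of a family $S\to\cM_s$ over a smooth complete curve \cite[Theorem A.8]{AHH}. After a finite cover, this family lifts to $[W_s/G]$, and the Harder--Narasimhan slopes of $\EE$ are integers. Let $\chi$ be the one-parameter subgroup with these slopes as weights, and let $z$ be the section of $Z_\EE\to S$ given by the lift.

The Rees construction degenerates $\EE$ to its graded bundle. It degenerates $z$ to the union of a $\chi$-fixed section $z_0$ and some curves in fibres. Twist $z_0$, by means of $\chi$, with a line bundle of degree $-1$. This gives a section $z_1$ of $Z_{\mathcal E}$, where $\mathcal E$ is semistable of degree zero. For general $p\in S$,
\[
0=N\cdot z\ge N\cdot z_0=N\cdot z_1+\operatorname{wt}(z(p),\chi).
\]
Both terms on the right are non-negative, so both vanish. Vanishing of the weight shows that $s$ is generically nonzero on $z_1$. Vanishing of the degree then shows that $s$ is nowhere zero on $z_1$.

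By \eqref{E:proper}, the limit under $\chi$ of the generic point of our family exists in $W_s$. It has the same image in $M'_s$ as that generic point. Using \eqref{E:proper} again, it extends over a finite cover of $S$ to a lift of $z_1$. We obtain a family in $\cM_s$ with Hodge bundle $\mathcal E$ and non-constant image in $M'_s$. This contradicts Lemma \ref{L:zero}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Proposition \ref{P:sections}, $\SM_{g,n}(v)$ is the union of the open substacks $\cM_s$ of $\cX_n$. This proves (1).

The sections of $L$ define a morphism from $\SM_{g,n}(v)$ to the projective variety $\M_{g,n}(v)$, and an ample line bundle pulls back to a multiple of $L$. Being a good moduli space is local on the target, so (2) follows from Propositions \ref{P:gms} and \ref{P:affine}.

For fixed $g$ and $n$, only finitely many inequalities \eqref{E:stable} occur. Each is non-strict, and becomes affine linear in $v$ after multiplication by $2-\alpha+\gamma$. An inequality that fails at $v$ also fails near $v$, which gives the open immersions in (3). The universal property of good moduli spaces gives the bottom row, whose morphisms are projective because the varieties are.
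\end{proof}

\end{document}
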